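\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\title[Nonlinear elastic waves in anisotropic media]{The Inverse Boundary Value Problem for nonlinear elastic waves in fully anisotropic media}
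\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equations of nonlinear elastodynamics in a bounded domain of $\R^3$, for a smooth inhomogeneous material without symmetries. We prove that the displacement-to-traction map for small data determines the density, all $21$ components of the stiffness tensor, and the elastic constants of every higher order, with no gauge freedom. One of the two media being compared is assumed to have a generic stiffness tensor and a simple fastest wave. The other one is arbitrary. Nothing is assumed about the geometry of the rays, and nothing about the nonlinearity beyond frame indifference. The observation time is the one needed by the fastest wave.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Kurylev, Lassas and Uhlmann \cite{KLU}, the interaction of waves has been used to solve many inverse problems for nonlinear hyperbolic equations, see for example \cite{CLZ,FLO,FO,HUZ,NS}. Nonlinearities that are quadratic in the gradient were treated by Wang and Zhou \cite{WZ} with interior sources, and by Uhlmann and Zhang \cite{UZ} with boundary data. In \cite{UZ} the conformal class of a Lorentzian metric is recovered with no assumption on conjugate points, provided that a certain part of the nonlinearity is not a null form.

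These results concern equations with a single light cone. Elastic waves are a basic physical example of a nonlinearity of gradient type, and they are not of this kind. There are three wave speeds, they depend on the direction, and they can coincide. It is a long-standing question, motivated by seismology, whether boundary measurements determine a general anisotropic elastic body. In this paper we answer it for the nonlinear equations and generic stiffness tensors.

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary and outward unit normal $\nu$. Let $\Sym$ be the space of symmetric $3\times3$ matrices. A \emph{medium} consists of a smooth density $\rho>0$ on $\overline\Omega$ and a stored energy $W(x,E)$, smooth for $x\in\overline\Omega$ and small $E\in\Sym$, with Taylor expansion
\begin{equation}\label{eq_W}
W(x,E)\sim\sum_{m\geq2}\frac1{m!}\,c^{(m)}(x)(E,\dots,E).
\end{equation}
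The \emph{stiffness tensor} $c=c^{(2)}$ is a symmetric bilinear form on $\Sym$, which is required to be positive definite. By frame indifference, the energy of a displacement $u$ depends on $G=\nabla u=(\partial_ku_i)$ through the strain. That is, it equals
\begin{equation}\label{eq_w}
w(x,G)=W\big(x,\tfrac12(G+G^T+G^TG)\big).
\end{equation}
With $w'=\partial w/\partial G$, the equations of motion are
\begin{equation}\label{eq_main}
\begin{aligned}
\rho\,\partial_t^2u-\dv w'(x,\nabla u)&=0&&\text{in }(0,T)\times\Omega,\\
u&=f&&\text{on }(0,T)\times\partial\Omega,\\
u=\partial_tu&=0&&\text{at }t=0.
\end{aligned}
\end{equation}
For small $f\in C_c^\infty((0,T)\times\partial\Omega;\R^3)$ the displacement-to-traction map is
\[
\Lambda f=w'(x,\nabla u)\nu\,|_{(0,T)\times\partial\Omega}.
\]

\subsection{Main results}

Write $a=c/\rho$ and $p\odot\xi=\frac12(p\otimes\xi+\xi\otimes p)$. The Christoffel matrix $\Gamma(x,\xi)\in\Sym$ is defined by
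\[
p\cdot\Gamma(x,\xi)p=a(x)(p\odot\xi,p\odot\xi).
\]
Let $H(x,\xi)$ be the square root of its largest eigenvalue. This is a norm in $\xi$. The dual norm defines lengths of curves and a distance $d$, the travel time of the fastest wave.

In Definition \ref{df_generic} we call a stiffness tensor \emph{generic} if it satisfies three explicit algebraic conditions. They hold outside a proper algebraic subset of the $21$-dimensional space of stiffness tensors. We use two assumptions.
\begin{enumerate}
\item[(A1)] The largest eigenvalue of $\Gamma(x,\xi)$ is simple for $x\in\overline\Omega$ and $\xi\neq0$.
\item[(A2)] The tensor $c(x)$ is generic for $x$ in a dense subset of $\Omega$, and for $x$ in a dense subset of $\partial\Omega$.
\end{enumerate}

\begin{thm}\label{thm_linear}
Let $(\rho_j,W_j)$, $j=1,2$, be two media on $\overline\Omega$, the first of which satisfies {\rm(A1)} and {\rm(A2)}. Suppose that $\Lambda_1f=\Lambda_2f$ for all $f$ in a neighborhood of zero in $C_c^\infty((0,T)\times\partial\Omega;\R^3)$. Then
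\[
\rho_1=\rho_2\quad\text{and}\quad c_1=c_2\qquad\text{in }\ \Omega_T=\{x\in\Omega:\ d_1(x,\partial\Omega)<T/2\}.
\]
In particular, they agree in all of $\Omega$ if $T>2\max_xd_1(x,\partial\Omega)$.
\end{thm}

The same data determine the nonlinearity.

\begin{thm}\label{thm_nonlinear}
Under the assumptions of Theorem \ref{thm_linear}, we have $c_1^{(m)}=c_2^{(m)}$ in $\Omega_T$ for every $m\geq3$.
\end{thm}

\begin{remark}
Condition (A1) is open and holds for all isotropic media. For any smooth field $c$, the field $c+c_0$ satisfies (A2) for almost every constant tensor $c_0$, since it is enough to test countably many points. The rays may have conjugate points and may be trapped, and the two slower speeds may cross in any way. The set $\Omega_T$ is optimal in the sense that, by finite speed of propagation, the derivatives of $\Lambda$ at zero do not depend on the medium outside its closure.
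\end{remark}

For isotropic media the linear problem was studied in \cite{Ra,SUV} and the nonlinear one in \cite{dHUW,UZh1,UZh2}, under geometric assumptions such as simplicity or a convex foliation. Uniqueness for the static isotropic problem has recently been announced in \cite{OAI}. For anisotropic media, the earlier uniqueness results that we know of require piecewise constant coefficients \cite{CNO}, or a symmetry together with piecewise analyticity \cite{dHNZ}, or transverse isotropy and a convex foliation \cite{dHUV}. The Finsler geometry of the fastest wave is recovered in \cite{dHILS}, up to diffeomorphisms, from the travel times of sources at all interior points. To our knowledge Theorem \ref{thm_linear} is the first uniqueness theorem for smooth, fully anisotropic media from boundary data. It has two limitations. It uses the nonlinearity, so it does not settle the linear problem. It also does not cover a first medium that is isotropic or transversely isotropic in an open set.

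The proof uses only the fastest waves. Three Gaussian beams are made to interact, and the result is tested against a fourth one, as in \cite{FLO,FO} for scalar equations. The frequencies are chosen so that no pair of beams emits a slower wave, and thus multiple characteristics are never met. The main new step is Proposition \ref{pp_A}. It shows that frame indifference alone forces the interaction to be nontrivial, and that its strength determines the density. This replaces the hypothesis on null forms in \cite{UZ,WZ}.

The interactions give the speed of the fastest wave up to a local diffeomorphism, and an algebraic rigidity statement, Proposition \ref{pp_rigid}, removes the diffeomorphism and gives the stiffness tensor. The idea of using the irreducibility of a generic slowness surface is due to de Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{dHILV}, who study whether this surface determines the tensor in fixed Cartesian coordinates. We have to allow an unknown linear change of variables. Our argument for this follows the classical theory of symmetric determinantal surfaces \cite{Be,Ca}.

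The paper is organized in the following way. Section \ref{sec_well} recalls the forward problem, and Section \ref{sec_prelim} contains the Gaussian beams and the asymptotic expansion. Section \ref{sec_slow} studies the slowness surface, and Section \ref{sec_three} the interaction coefficient. In Section \ref{sec_bdry} we determine the jets of $\rho$ and $c$ on the boundary. The two theorems are proved in Sections \ref{sec_proof1} and \ref{sec_proof2}.

\section{Local well-posedness}\label{sec_well}

Let $e(u)=\sym\nabla u$, and let
\[
\cP u=\rho\,\partial_t^2u-\dv(c\,e(u))
\]
be the linearized operator. We use two standard consequences of the energy method of \cite{DH}, see also \cite{dHUW,UZh1}.

First, suppose that $h$ and $f$ are smooth and vanish near $t=0$. Then the problem $\cP u=h$, $u|_{\partial\Omega}=f$ has a unique smooth solution with zero initial data. Each of its $C^k$ norms is bounded by some $C^{k'}$ norm of $(h,f)$. We call it the forward solution. Backward solutions are defined in the same way starting from $t=T$.

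Second, if $f=\sum\epsilon_if_i$ is a finite sum with $f_i\in C_c^\infty$, then for small $\epsilon$ the problem \eqref{eq_main} has a unique small smooth solution, and it depends smoothly on $\epsilon$.

The speed of propagation is given by $H$, whether or not (A1) holds.

\begin{lm}\label{lm_speed}
Let $\psi$ be Lipschitz on $\overline\Omega$, with $H(x,\nabla\psi)\leq1$ almost everywhere. If $h$ and $f$ vanish in $\{t<\psi(x)\}$, then so does the forward solution.
\end{lm}

\begin{proof}
Let $\mathcal E=\frac12(\rho|u_t|^2+c(e(u),e(u)))$. By the Cauchy--Schwarz inequality,
\[
|c(e(u),u_t\odot\nabla\psi)|\leq c(e(u),e(u))^{1/2}\rho^{1/2}|u_t|\,H(x,\nabla\psi)\leq\mathcal E.
\]
Hence
\[
\frac d{dt}\int_\Omega(\psi-t)_+\,\mathcal E\,dx=-\int_{\{\psi>t\}}\big(\mathcal E+c(e(u),u_t\odot\nabla\psi)\big)\,dx\leq0.\qedhere
\]
\end{proof}

The lemma applies to distance functions of $d$ and to their negatives. Reversing time gives the corresponding statement for backward solutions.

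\section{Preliminaries and the asymptotic expansion}\label{sec_prelim}

\subsection{Notations}

Dot products are bilinear, also for complex vectors. Covectors in space-time are written $\zeta=(\tau,\xi)$, and we put
\[
P(\zeta)=\Gamma(\xi)-\tau^2I,\qquad\chi(\zeta)=\det P(\zeta),\qquad B_a(p,\xi)=a(p\odot\xi,p\odot\xi).
\]
The point $x$ is often omitted. We say that $\zeta$ is characteristic if $\chi(\zeta)=0$. Note the symmetry
\begin{equation}\label{eq_swap}
B_a(p,\xi)=B_a(\xi,p).
\end{equation}
The map $a\mapsto B_a$ is injective. Indeed, the complex matrices $p\odot\xi$ fill the irreducible cubic hypersurface $\{\det=0\}$, which lies in no quadric.

Suppose the largest eigenvalue of $\Gamma(\xi)$ is simple for all real $\xi\neq0$. Then $H$ is real analytic there. If $p_0$ is a corresponding unit eigenvector at $\xi_0$, then $H(\xi)^2\geq B_a(p_0,\xi)$, with equality at $\xi_0$. So the Hessian of $H^2$ is positive definite. Thus $H$ defines a reversible Finsler metric, for which we use the basic facts on geodesics from \cite{BCS}. The surface
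\[
\Sigma=\Sigma_x=\{\theta\in\R^3:\ H(x,\theta)=1\}
\]
is a sphere with positive curvature. For $\theta\in\Sigma$ we choose a unit eigenvector $p(\theta)$ for the largest eigenvalue, analytic in $\theta$, and write
\[
\hat\theta=(-1,\theta),\qquad e(\theta)=p(\theta)\odot\theta.
\]
A \emph{ray} is a curve $(t,x(t))$, where $(x(t),\theta(t))$ is a trajectory of the Hamiltonian flow of $H$ with $H=1$.

A family of smooth functions depending on $\lambda\geq1$ is \emph{negligible} if all its $C^k$ norms are $O(\lambda^{-\infty})$. All families below have polynomially bounded $C^k$ norms, so multiplication by them preserves negligibility.

\subsection{Gaussian beams}

\begin{lm}\label{lm_beam}
Consider a ray over a compact time interval, along which the largest eigenvalue is simple, and let $\kappa\in\R\setminus0$. There is a family
\[
v\sim e^{i\lambda\varphi}(b_0+\lambda^{-1}b_1+\cdots),
\]
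supported in any given neighborhood of the ray, such that $\cP v$ is negligible and $\im\varphi\geq C|x-x(t)|^2$ with $C>0$. On the ray,
\[
\varphi=0,\qquad d\varphi=\kappa\hat\theta(t),\qquad b_0=\rho^{-1/2}\alpha(t)\,p(\theta(t)),\qquad\alpha(t)\neq0.
\]
The Taylor coefficients of $\varphi$ and $b_l$ along the ray are obtained from their initial values by solving ordinary differential equations. The equations for $\varphi$ and $\alpha$ involve only $H$.
\end{lm}

\begin{proof}
This is the construction of \cite{Ral}, and we recall it to identify the factor $\rho^{-1/2}$. By scaling and complex conjugation we may take $\kappa=1$. Extend $H$ and $p$ holomorphically in $\xi$. Solve $\varphi_t+H(x,\nabla\varphi)=0$ to infinite order on the ray, starting from a spatial Hessian with positive definite imaginary part. The Riccati equation preserves this property. We have
\[
e^{-i\lambda\varphi}\cP e^{i\lambda\varphi}=\lambda^2\rho P(d\varphi)+i\lambda\mathcal L+\cP,
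\]
where $\mathcal L$ has order one. So we must solve $\rho P(d\varphi)b_{l+1}+i\mathcal Lb_l+\cP b_{l-1}=0$ to infinite order on the ray.

To infinite order, $P(d\varphi)$ annihilates $p=p(x,\nabla\varphi)$, and it is invertible on $p^\perp$. The component of $b_{l+1}$ in $p^\perp$ is therefore found algebraically, and the dot product of the equation with $p$ is a transport equation for $p\cdot b_l$. By the symmetry of $c$,
\[
\beta p\cdot\mathcal L(\beta p)=\partial_t(\rho\beta^2\varphi_t)+\dv\big(\rho\beta^2\varphi_t\,\partial_\xi H(x,\nabla\varphi)\big).
\]
Hence the transport is along the ray. For $b_0=\beta p$, the equation for $\alpha=\rho^{1/2}\beta$ involves only $H$ and $\varphi$. Borel summation completes the construction.
\end{proof}

\subsection{Asymptotic expansion}

Let $f=\sum\epsilon_if_i$. For a set $J$ of indices, let $u_J$ be the derivative of the solution of \eqref{eq_main} with respect to all $\epsilon_i$, $i\in J$, at $\epsilon=0$. Then $u_i$ is the forward solution of $\cP u_i=0$ with boundary value $f_i$. For $|J|\geq2$, $u_J$ is the forward solution with zero boundary value of
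\begin{equation}\label{eq_uJ}
\cP u_J=\dv F_J,\qquad F_J=\sum w^{(k+1)}(x,0)(\nabla u_{J_1},\dots,\nabla u_{J_k},\,\cdot\,).
\end{equation}
The sum is over the partitions of $J$ into $k\geq2$ nonempty parts. Let $u_0$ be the backward solution of $\cP u_0=0$ with boundary value $f_0$. Integration by parts gives
\begin{equation}\label{eq_I}
\cI:=\int_0^T\!\!\int_\Omega F_J:\nabla u_0\,dx\,dt=\int_0^T\!\!\int_{\partial\Omega}f_0\cdot\partial_\epsilon^J\Lambda f\,|_{\epsilon=0}\,dS\,dt.
\end{equation}
Thus $\Lambda$ determines $\cI$. By multilinearity we may use complex $f_i$.

\section{The slowness surface}\label{sec_slow}

In this section the point $x$ is fixed. The complex slowness surface of $a$ is the sextic $S=\{\chi=0\}\subset\PP^3$.

\subsection{Generic stiffness tensors}

The complex symmetric $3\times3$ matrices of rank $2$, $1$ and $0$ form manifolds of codimension $1$, $3$ and $6$.

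\begin{df}\label{df_generic}
A symmetric bilinear form $a$ on $\Sym$ is \emph{generic} if the following hold.
\begin{enumerate}
\item[(G1)] The map $P$, defined on $\C^4\setminus0$, is transversal to these three manifolds.
\item[(G2)] If $M\in GL_3(\C)$ and $B_a(Mp,\xi)=B_a(p,M\xi)$ for all $p,\xi$, then $M$ is scalar.
\item[(G3)] There are $p,\xi\in\C^3$ with $p\cdot p=\xi\cdot\xi=1$ such that $p$ is an eigenvector of $\Gamma(\xi)$, $\xi$ is an eigenvector of $\Gamma(p)$, and $a(I,p\otimes p)\neq a(I,\xi\otimes\xi)$.
\end{enumerate}
\end{df}

The conditions are invariant under scaling, so $c$ is generic if and only if $c/\rho$ is.

\begin{lm}
The forms that are not generic lie in a proper algebraic subset.
\end{lm}

\begin{proof}
We allow complex $a$. By Chevalley's theorem each condition defines a constructible subset of $\C^{21}$. It is therefore enough to show that each of these sets has positive measure.

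If $\xi\neq0$, then $p\mapsto p\odot\xi$ is injective, so $a\mapsto\Gamma(\xi)$ is onto the symmetric matrices. If $\xi=0$ and $\tau\ne0$, then $P$ is invertible. By Sard's theorem (G1) holds for almost every $a$. For the same reason $\{\det\Gamma=0\}\subset\PP^2$ is a smooth sextic curve for almost every $a$.

A matrix $M$ as in (G2) satisfies $\Gamma(M\xi)=M^T\Gamma(\xi)M$, so it preserves this curve. A smooth plane sextic has finitely many automorphisms. Hence $M$ has finite order in $PGL_3$. It is diagonalizable, say $Mv_i=m_iv_i$, and it lies in one of countably many conjugacy classes of $PGL_3$.

Write $B_a(p,\xi)=\mathcal B(p\otimes p,\xi\otimes\xi)$, where $\mathcal B$ is a symmetric bilinear form on $\Sym$. The linear map $a\mapsto\mathcal B$ is injective, hence bijective. The condition on $M$ gives
\[
\mathcal B(v_i\odot v_k,v_i\odot v_l)=0\qquad\text{for all $i$, whenever }m_k\neq m_l.
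\]
If $M$ has three distinct eigenvalues, these are $9$ independent equations and the conjugacy class has dimension $6$. If it has two, there are $6$ equations and the class has dimension $4$. So (G2) holds for almost every $a$.

The eigenvector conditions in (G3) say that $(p,\xi)$ is a critical point of $B_a$ on $\{p\cdot p=\xi\cdot\xi=1\}$. Take
\[
a(E,E)=E_{11}^2+2E_{22}^2+4E_{13}^2+4E_{23}^2,\qquad p=(1,0,0),\qquad\xi=(0,1,0).
\]
Near this point $B_a=\xi_1^2+2p_2^2+\xi_3^2+p_3^2$ up to higher order terms, so it is a nondegenerate critical point. Also $a(I,p\otimes p)=1$ and $a(I,\xi\otimes\xi)=2$. By the implicit function theorem, (G3) holds in a neighborhood of this $a$.
\end{proof}

For the rest of this section, $a$ is real, positive definite and generic, and the largest eigenvalue of $\Gamma(\xi)$ is simple for real $\xi\neq0$.

\subsection{The polarization}

By (G1), $P$ has rank $2$ and $d\chi\neq0$ on $S$, except at finitely many points where the rank is $1$. Near such a point, a Schur complement reduces $P$ to
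\begin{equation}\label{eq_node}
1\oplus\begin{pmatrix}z_1&z_2\\z_2&z_3\end{pmatrix},
\end{equation}
and transversality means that $z_1,z_2,z_3$ are local coordinates on $\PP^3$. So these points are nodes $z_1z_3=z_2^2$. Let $S^\circ$ be the complement of the nodes in $S$. We use the following classical facts.
\begin{enumerate}
\item[(S1)] The polynomial $\chi$ is irreducible, since two factors would vanish simultaneously on a curve. Hence it divides every homogeneous polynomial that vanishes at $\hat\theta$ for all $\theta$ in a nonempty open subset of $\Sigma$.
\item[(S2)] A holomorphic function on the cone over $S^\circ$ that is homogeneous of degree $m\geq0$ is the restriction of a homogeneous polynomial. This holds because $S$ is normal and $H^1(\PP^3,\mathcal O(m-6))=0$.
\item[(S3)] Like every hypersurface in $\PP^3$, smooth or not, $S$ is simply connected. This is the Lefschetz theorem \cite[\S7]{Mi}.
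\end{enumerate}

On the cone over $S^\circ$ the adjugate matrix $P^\#$ is symmetric of rank one. So
\[
P^\#=\bp\otimes\bp,
\]
where $\bp$ spans $\ker P$, is holomorphic and homogeneous of degree $2$, and is defined up to sign. In the model \eqref{eq_node} we can write $(z_1,z_2,z_3)=(s_1^2,s_1s_2,s_2^2)$ and $\bp=(0,s_2,-s_1)$. Thus a punctured neighborhood of a node has fundamental group $\mathbb Z/2$, and its generator changes the sign of $\bp$. Moreover, every line in the kernel of $P$ at a node is a limit of lines $\C\bp$. Together with (S1) this gives the following.
\begin{enumerate}
\item[(S4)] Let $\Delta(\xi)$ be a symmetric matrix of quadratic forms, and suppose $p(\theta)\cdot\Delta(\theta)p(\theta)=0$ on a nonempty open subset of $\Sigma$. Then $\tr(\Delta P^\#)=0$ on $S$. Hence $p\cdot\Delta(\xi)p=0$ whenever $\xi\in\C^3$ and $p$ is an eigenvector of $\Gamma(\xi)$.
\end{enumerate}

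\begin{lm}\label{lm_const}
\begin{enumerate}
\item[(a)] Let $\bq$ be a holomorphic vector on the cone over $S^\circ$, homogeneous of degree $2$ and defined up to sign, such that $\bq\otimes\bp$ is single valued. Then $\bq=C\bp$ for a constant matrix $C$.
\item[(b)] If $D(\zeta)$ is a matrix of quadratic forms with $D\bp=0$, then $D=CP$ for a constant matrix $C$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) By (S2), $\bq\otimes\bp$ is the restriction of a matrix $Y$ of quartic forms. The sextic matrix $YP$ vanishes on $S$, so $YP=\chi C$ and $Y=CP^\#$.

(b) The sextic matrix $DP^\#$ vanishes on $S$, so it equals $\chi C$.
\end{proof}

\subsection{Rigidity}

\begin{pp}\label{pp_rigid}
Let $\tilde a$ be any real positive definite stiffness tensor, with associated $\tilde\Gamma$ and $\tilde H$. Let $L\in GL_3(\R)$, and suppose $\tilde H(L\xi)=H(\xi)$ on a nonempty open set. Then $L$ is a multiple of an orthogonal matrix. If $L=I$, then $\tilde a=a$.
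\end{pp}

\begin{proof}
Put $\tilde P(\zeta)=\tilde\Gamma(L\xi)-\tau^2I$. By (S1) and a comparison of the coefficients of $\tau^6$, we have $\det\tilde P=\chi$. So $\tilde P$ has rank $2$ on $S^\circ$, where $d\chi\neq0$, and $\tilde P^\#=\tilde\bp\otimes\tilde\bp$ there.

We claim that $\tilde P$ has rank $1$ at every node. It cannot have rank $0$, since $\chi$ vanishes only to second order. Where it has rank $1$, it reduces to the form \eqref{eq_node} with some functions $\tilde z_i$. These are coordinates, because $\tilde z_1\tilde z_3-\tilde z_2^2$ has a nondegenerate Hessian. So $\tilde P$, like $P$, is transversal to the matrices of rank $0$ and $1$.

The symmetric matrices of quadratic forms on $\C^4$ with this property form a Zariski open set, which is connected. On it, the number of points of rank $1$ in $\PP^3$ is locally constant, by compactness and the implicit function theorem. Hence $\tilde P$ has as many such points as $P$, which proves the claim.

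Therefore $\bp$ and $\tilde\bp$ both change sign around each node. The double cover of $S^\circ$ defined by $\pm\tilde\bp\otimes\bp$ is then trivial near the nodes, and it extends to an unramified cover of $S$. By (S3) it is trivial. Lemma \ref{lm_const} gives first $\tilde\bp=C\bp$ with $C\neq0$, and then $\tilde PC=C'P$. Setting $\xi=0$ shows that $C'=C$. Thus
\[
\tilde\Gamma(L\xi)\,C=C\,\Gamma(\xi).
\]
Taking the real or the imaginary part, we may assume that $C$ is real. Then $C^TC$ commutes with every $\Gamma(\xi)$. It is scalar, since otherwise its eigenspaces would give a factorization of $\chi$. So we may take $C$ orthogonal, and
\[
B_{\tilde a}(Cp,L\xi)=B_a(p,\xi).
\]
With $M=C^{-1}L$ we obtain $B_a(Mp,\xi)=B_{\tilde a}(Lp,L\xi)$. By \eqref{eq_swap} for $\tilde a$ and for $a$, this equals $B_a(p,M\xi)$. So $M$ is scalar by (G2). If $L=I$, then $C=\pm I$ and $B_{\tilde a}=B_a$.
\end{proof}

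We also need an infinitesimal version.

\begin{lm}\label{lm_quadric}
Let $a'$ be a symmetric bilinear form on $\Sym$ with $a'(e(\theta),e(\theta))=0$ on a nonempty open subset of $\Sigma$. Then $a'=0$. In particular, the matrices $e(\theta)$ with $\theta$ in such a subset span $\Sym$.
\end{lm}

\begin{proof}
Let $\Delta$ be the Christoffel matrix of $a'$, and put $Y=\partial_s(P+s\Delta)^\#|_{s=0}$. By (S4),
\[
PY+\Delta P^\#=\tr(\Delta P^\#)\,I=0\qquad\text{on }S.
\]
Hence $PYP=0$ on $S$. On $S^\circ$ this means that $Y=\bq\otimes\bp+\bp\otimes\bq$ for a unique $\bq$, and then $P\bq+\Delta\bp=0$. Since $\bq$ changes sign together with $\bp$, Lemma \ref{lm_const} gives $\bq=C\bp$ and $PC+\Delta=C'P$. Again $C'=C$, so $\Delta=C\Gamma-\Gamma C$.

As $\Delta$ is symmetric, we may replace $C$ by its antisymmetric part. Then
\[
B_{a'}(p,\xi)=-\partial_sB_a(e^{sC}p,\xi)|_{s=0}.
\]
By \eqref{eq_swap} for $a'$ and $a$, the function $B_a(e^{sC}p,e^{-sC}\xi)$ is independent of $s$. By (G2), $e^{sC}$ is scalar. So $C=0$ and $a'=0$. For the last statement, apply this to the square of a linear form.
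\end{proof}

Let $\Pi_\theta=\{(\tau,\xi):\ \tau+\partial_\xi H(\theta)\cdot\xi=0\}$ be the tangent plane of $S$ at $\hat\theta$.

\begin{lm}\label{lm_tangent}
For $\theta$ in a dense subset of $\Sigma$, the complex plane $\Pi_\theta$ contains no node, and the restriction of $\chi$ to it is irreducible.
\end{lm}

\begin{proof}
Since $\Sigma$ has positive curvature, the dual variety $S^*$ is a surface. The biduality theorem \cite[Chapter 1]{GKZ} states that $S^{**}=S$, and that a plane which is a smooth point of $S^*$ touches $S^\circ$ at only one point. In particular $S^*$ is not a plane, so a general tangent plane of $S$ misses the nodes.

By (S1), for a dense set of $\theta$ the only singular point of the curve defined by $\chi$ in $\Pi_\theta$ is therefore $\hat\theta$. It is an ordinary double point, again because of the curvature. If the restriction of $\chi$ had factors of positive degrees $k$ and $6-k$, they would meet only there, and transversally. B\'ezout's theorem would give $k(6-k)=1$, which is impossible.
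\end{proof}

\section{The nonlinear interaction of three waves}\label{sec_three}

We keep the assumptions on $a$, and write $a^{(m)}=c^{(m)}/\rho$. Let $\cT$ and $\cQ$ be the third and fourth derivatives of $w/\rho$ at $G=0$. We write $\cT(G,G')$ for the matrix $\cT(G,G',\cdot)$. By \eqref{eq_W} and \eqref{eq_w}, with $e_i=\sym G_i$,
\begin{equation}\label{eq_T}
\cT(G_1,G_2,G_3)=a^{(3)}(e_1,e_2,e_3)+\sum_{(i,k,l)}a\big(e_i,\sym(G_k^TG_l)\big).
\end{equation}
Here and below $(i,k,l)$ runs over the three cyclic permutations of $(1,2,3)$.

\subsection{The interaction coefficient}

Let $\cX$ be the set of quadruples $(\theta_0,\dots,\theta_3)$ of distinct coplanar points of $\Sigma$. No three points of $\Sigma$ are collinear. So for each quadruple there are nonzero numbers $\kappa_i$, unique if we require $\kappa_0=1$, such that
\[
\zeta_0+\zeta_1+\zeta_2+\zeta_3=0,\qquad\zeta_i=(\tau_i,\xi_i)=\kappa_i\hat\theta_i.
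\]
Put $G_i=p(\theta_i)\otimes\xi_i$, $\zeta_{kl}=\zeta_k+\zeta_l$ and $\xi_{kl}=\xi_k+\xi_l$. If no $\zeta_{kl}$ is characteristic, we define
\begin{equation}\label{eq_A}
\cA=\cQ(G_0,G_1,G_2,G_3)-\sum_{(i,k,l)}\cT(G_0,G_i)\xi_{kl}\cdot P(\zeta_{kl})^{-1}\cT(G_k,G_l)\xi_{kl}.
\end{equation}
The next lemma shows that $\cA$ is defined on a dense open subset of $\cX$.

\begin{lm}\label{lm_res}
\begin{enumerate}
\item[(a)] For any positive definite stiffness tensor and any $\theta\neq\theta'$, the covector $\kappa\hat\theta+\kappa'\hat\theta'$ is characteristic for only finitely many ratios $\kappa:\kappa'$.
\item[(b)] For fixed $\theta_1,\theta_2,\theta_3$, each ratio $\kappa_k:\kappa_l$ with $1\leq k<l\leq3$ is an injective function of $\theta_0$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) The homogeneous polynomial $\chi(\kappa\hat\theta+\kappa'\hat\theta')$ takes the value $\det\Gamma(\theta-\theta')>0$ at $(1,-1)$.

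(b) Let $i$ be the third index. The covectors $\zeta_{kl}$ and $\hat\theta_i$ span the same plane as $\hat\theta_0$ and $\hat\theta_i$. So the ratio determines the line through $\theta_i$ and $\theta_0$, which meets $\Sigma$ only at these two points.
\end{proof}

\subsection{The recovery of the density and of the first nonlinear terms}

\begin{pp}\label{pp_A}
Let $\cA_1$ and $\cA_2$ be the coefficients \eqref{eq_A} of two energies with the same tensor $a$ and arbitrary $a_j^{(3)}$, $a_j^{(4)}$. Let $\mu_1>0$ and $\mu_2\geq0$. If
\begin{equation}\label{eq_AA}
\mu_1^2\cA_1=\mu_2^2\cA_2
\end{equation}
on a nonempty open subset of $\cX$, then
\[
\mu_1=\mu_2,\qquad a_1^{(3)}=a_2^{(3)},\qquad a_1^{(4)}=a_2^{(4)}.
\]
In particular, taking $\mu_2=0$, the coefficient $\cA_1$ vanishes on no nonempty open subset of $\cX$.
\end{pp}

\begin{proof}
\emph{Step 1: analytic continuation.} The plane through three distinct points of $\Sigma$ cuts $\Sigma$ transversally in a closed curve. So $\cX$ is an analytic manifold, fibered over the connected set of triples $(\theta_1,\theta_2,\theta_3)$, with three arcs as fiber. It has three components, and permuting the indices $1,2,3$ permutes them transitively. The coefficients $\cA_j$ are invariant under these permutations, and they become analytic after multiplication by $\prod\chi(\zeta_{kl})$. Hence \eqref{eq_AA} holds wherever it makes sense.

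\emph{Step 2: scattering at small angles.} Let $\theta\neq\theta'$ be points of $\Sigma$. By Lemma \ref{lm_res}, choose $\kappa>0$ such that $\hat\theta\pm\kappa\hat\theta'$ are not characteristic. Let $\zeta=(\tau,\xi)\in\Pi_\theta\cap\Pi_{\theta'}$ be real and not characteristic. Such covectors exist, since this two-dimensional space contains a nonzero one with $\tau=0$.

As $\Pi_\theta\neq\Pi_{\theta'}$, there is a curve $\zeta(s)=s\zeta+O(s^2)$ such that $\hat\theta+\zeta(s)$ and $\kappa\hat\theta'-\zeta(s)$ both lie on the cone $\tau+H(\xi)=0$. For small $s\neq0$ the covectors
\begin{equation}\label{eq_forward}
\zeta_0=\hat\theta,\qquad\zeta_1=-\hat\theta-\zeta(s),\qquad\zeta_2=\kappa\hat\theta',\qquad\zeta_3=-\kappa\hat\theta'+\zeta(s)
\end{equation}
define a point of $\cX$. Let $s\to0$. The term of \eqref{eq_A} that contains $P(\zeta_{23})^{-1}$ is homogeneous of degree zero in $\zeta_{23}=\zeta(s)$. All other terms have limits that do not depend on $\zeta$. Put
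\[
\sigma_j(\theta)=\cT_j\big(p(\theta)\otimes\theta,\,p(\theta)\otimes\theta\big).
\]
It follows from \eqref{eq_AA} that
\[
R_{\theta,\theta'}(\zeta)=\mu_1^2\,\sigma_1(\theta)\xi\cdot P(\zeta)^{-1}\sigma_1(\theta')\xi-\mu_2^2\,\sigma_2(\theta)\xi\cdot P(\zeta)^{-1}\sigma_2(\theta')\xi
\]
is constant on the noncharacteristic part of $\Pi_\theta\cap\Pi_{\theta'}$.

Now let $\theta'$ tend to $\theta$ along a tangent direction $\dot\theta$. Then $\Pi_\theta\cap\Pi_{\theta'}$ tends to
\[
\{\zeta\in\Pi_\theta:\ \xi\cdot\partial_\xi^2H(\theta)\dot\theta=0\}.
\]
The vectors $\partial_\xi^2H(\theta)\dot\theta$ fill $\theta^\perp$. So every two-dimensional subspace of $\Pi_\theta$ that contains $\hat\theta$ arises in this way. Therefore the rational function $R_{\theta,\theta}$ on $\Pi_\theta$ is invariant under translations by multiples of $\hat\theta$. This remains true on the complexification of $\Pi_\theta$.

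\emph{Step 3: absence of poles.} Take $\theta$ as in Lemma \ref{lm_tangent}. The polar set of $R_{\theta,\theta}$ is a union of projective lines through $\hat\theta$. It is also contained in the irreducible sextic curve $S\cap\Pi_\theta$. So it is empty, and the polynomial $\chi R_{\theta,\theta}$ vanishes on this curve. That is,
\[
\mu_1^2\big(\bp\cdot\sigma_1(\theta)\xi\big)^2=\mu_2^2\big(\bp\cdot\sigma_2(\theta)\xi\big)^2\qquad\text{on }S\cap\Pi_\theta.
\]
By irreducibility, for one choice of the sign the vector $P^\#(\zeta)\big(\mu_1\sigma_1(\theta)\mp\mu_2\sigma_2(\theta)\big)\xi$ vanishes on the whole curve. It has degree $5$, so it vanishes identically on $\Pi_\theta$. The matrix $P^\#$ is invertible off the curve, and $\xi$ is arbitrary on $\Pi_\theta$. Hence
\begin{equation}\label{eq_sigma}
\mu_1\sigma_1(\theta)=\pm\mu_2\sigma_2(\theta).
\end{equation}
The two closed sets on which this holds cover $\Sigma$. So \eqref{eq_sigma} holds with a fixed sign on a nonempty open set.

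\emph{Step 4: frame indifference.} By \eqref{eq_T}, with $p=p(\theta)$ and $e=e(\theta)$,
\[
\tr\sigma_j(\theta)=(p\cdot p)\,a(I,\theta\otimes\theta)+2a(e,e)+a_j^{(3)}(I,e,e).
\]
Take the trace of \eqref{eq_sigma} and apply (S4). We find a symmetric bilinear form $a'$ on $\Sym$ such that
\[
(\mu_1\mp\mu_2)\,(p\cdot p)\,a(I,\xi\otimes\xi)+B_{a'}(p,\xi)=0
\]
whenever $p$ is an eigenvector of $\Gamma(\xi)$. Evaluate this at the pairs $(p,\xi)$ and $(\xi,p)$ given by (G3), and subtract. The unknown term $B_{a'}$ cancels by \eqref{eq_swap}, and we get $\mu_1=\pm\mu_2$. So the sign is positive and $\mu_1=\mu_2$.

Now \eqref{eq_sigma} reads $(a_1^{(3)}-a_2^{(3)})(e(\theta),e(\theta),E)=0$ for all $E\in\Sym$. Lemma \ref{lm_quadric} gives $a_1^{(3)}=a_2^{(3)}$. Then
\[
0=\cA_1-\cA_2=(a_1^{(4)}-a_2^{(4)})(\sym G_0,\dots,\sym G_3).
\]
Letting $s\to0$ in \eqref{eq_forward}, we see that $a_1^{(4)}-a_2^{(4)}$ vanishes at $(e(\theta),e(\theta),e(\theta'),e(\theta'))$. Two applications of Lemma \ref{lm_quadric} finish the proof.
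\end{proof}

\section{Determining the medium on the boundary}\label{sec_bdry}

This section uses only the first linearization of $\Lambda$.

\begin{pp}\label{pp_bdry}
Under the assumptions of Theorem \ref{thm_linear}, $\rho_1-\rho_2$ and $c_1-c_2$ vanish to infinite order on $\partial\Omega$.
\end{pp}

We use the Stroh formalism, see \cite{Ta}. Fix a boundary point with inward unit normal $n$, and let $\zeta'=(\tau,\xi')$ with $\xi'\cdot n=0$. Define $3\times3$ matrices by
\[
A=\rho\,\Gamma(n),\qquad q\cdot Rp=c(q\odot n,p\odot\xi'),\qquad K=\rho P(\zeta').
\]
Then $\rho P(\tau,\xi'+zn)=z^2A+z(R+R^T)+K$. This matrix annihilates $p$ if and only if $V=(p,(zA+R)p)$ satisfies $NV=zV$, where
\[
N(\zeta')=\begin{pmatrix}-A^{-1}R&A^{-1}\\R^TA^{-1}R-K&-R^TA^{-1}\end{pmatrix}.
\]
Up to a constant factor, the second component of $V$ is the traction of the corresponding plane wave. The matrix $N$ is polynomial in $\zeta'$, and
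\begin{equation}\label{eq_hom}
N(s\zeta')=sD_sN(\zeta')D_s^{-1},\qquad D_s=I\oplus sI.
\end{equation}
Call a real $\zeta'$ \emph{elliptic} if $P(\tau,\xi'+zn)$ is positive definite for all real $z$. This holds when $|\tau|/|\xi'|$ is small. Then $\C^6=E_+\oplus E_-$, where $E_\pm$ are the spectral subspaces of $N$ for $\pm\im z>0$. Both have dimension $3$.

\begin{lm}\label{lm_stroh}
Suppose that $c$ is generic. Let $N'(\zeta')$ be a polynomial $6\times6$ matrix satisfying \eqref{eq_hom}, whose upper left block annihilates $n$. If $N'E_+\subset E_+$ for a nonempty open set of elliptic $\zeta'$, then $N'=0$.
\end{lm}

\begin{proof}
The polynomial $z\mapsto\chi(\tau,\xi'+zn)$ has a constant nonzero leading coefficient. Since $\chi$ is irreducible, its six roots are distinct outside a proper algebraic set of $\zeta'\in\C^3$, and analytic continuation permutes them transitively.

Write $N'$ in a basis of eigenvectors of $N$. Draw an arrow from a root $z$ to a root $\tilde z$ if the $\tilde z$-component of $N'V_z$ does not vanish identically in $\zeta'$. Analytic continuation preserves the arrows. Call the \emph{block} of $z$ the set of roots that can be reached from $z$, including $z$ itself. By transitivity all blocks have the same size. So a block is the block of each of its elements, and the blocks form a partition. By hypothesis, at an elliptic $\zeta'$ in the given open set the roots with $\im z>0$ form a union of blocks.

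The sum of the roots in the block of $z$ is a single valued holomorphic function on the cone over $S$, outside a proper algebraic subset. It is locally bounded and homogeneous of degree one. By Riemann's extension theorem and (S2), it equals $\beta z+\ell(\zeta')$ with $\beta$ constant and $\ell$ linear. If the blocks had more than one element, then $\beta=0$ and all blocks would have the same sum. This is impossible for blocks in different half planes.

So $N'$ is diagonal. The same argument, applied to its eigenvalues, gives $N'=\beta N+\ell(\zeta')I$ for some $\beta$ and $\ell$. By the definition of $R$ we have $Rn=A\xi'$. Applying the upper left block to $n$, we get $-\beta\xi'+\ell(\zeta')n=0$. Hence $\beta=0$ and $\ell=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pp_bdry}]
Use local coordinates $(x',x_n)$, where $x_n$ is the Euclidean distance to $\partial\Omega$. Let $|\tau|/|\eta|$ be small, and let $h(t,x')$ be a smooth vector with small support. In either medium there is a family
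\begin{equation}\label{eq_layer}
v\sim e^{i\lambda(\tau t+\eta\cdot x')}\sum_{l\geq0}\lambda^{-l}U_l(t,x',\lambda x_n),
\end{equation}
cut off to small $x_n$, with boundary value $e^{i\lambda(\tau t+\eta\cdot x')}h$ and with $\cP v$ negligible. Indeed, expanding the coefficients in powers of $x_n$ gives equations for $U_l$ on the half line $y>0$. Their left side is $\rho P(\tau,\xi'+nD_y)U_l$, where $\xi'$ is the tangential gradient of $\eta\cdot x'$, and their right side involves only earlier terms. By positivity, each has a unique exponentially decreasing solution with a given value at $y=0$. The family $v$ has compact support in time. So it agrees with both the forward and the backward solution up to negligible errors.

The Cauchy data of the profiles $U_0$ fill $E_+$. Comparing the leading terms of the tractions, we see that the two media have the same $E_+$. At a boundary point where $c_1$ is generic, apply Lemma \ref{lm_stroh} to $N'=N_2-N_1$. This is allowed because the upper left block of each $N_j$ sends $n$ to $-\xi'$. We get $N_1=N_2$. The matrix $N$ determines $A$, $R$ and $K$, hence $\rho$ and $c$. By (A2), $\rho_1=\rho_2$ and $c_1=c_2$ on $\partial\Omega$.

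Suppose now that $(\rho_1-\rho_2,c_1-c_2)=x_n^k(\dot\rho,\dot c)+O(x_n^{k+1})$ with $k\geq1$. Equality of the linearized maps gives
\[
\int_0^T\!\!\int_\Omega(c_1-c_2)(e(u),e(v))-(\rho_1-\rho_2)\,u_t\cdot v_t\;dx\,dt=0
\]
for forward solutions $u$ of $\cP_1u=0$ and backward solutions $v$ of $\cP_2v=0$. Take $u$ and $\bar v$ of the form \eqref{eq_layer}, and consider the coefficient of $\lambda^{1-k}$. Since the boundary amplitudes are arbitrary, we obtain an identity at each boundary point.

Choose a point where $c_1$ is generic and a covector $\zeta'$ with distinct roots. Let $z$ and $\tilde z$ be roots with $\im z>0>\im\tilde z$, with polarizations $p,\tilde p$ and eigenvectors $V,\tilde V$. After division by $\int_0^\infty y^ke^{i(z-\tilde z)y}dy\neq0$, the identity is
\begin{equation}\label{eq_dot}
\dot c\big(\tilde p\odot(\xi'+\tilde zn),\,p\odot(\xi'+zn)\big)-\tau^2\dot\rho\;\tilde p\cdot p=0.
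\end{equation}
Let $\mathcal J$ exchange the two components of $\C^6=\C^3\oplus\C^3$. The matrix $\mathcal JN$ is symmetric, with bilinear form
\[
(\tilde p,\tilde q)\cdot\mathcal JN(p,q)=(\tilde q-R\tilde p)\cdot A^{-1}(q-Rp)-\tilde p\cdot Kp.
\]
So $E_+$ is the $\mathcal J$-orthogonal complement of $E_-$. Let $\dot N$ be the derivative of $N$ in the direction $(\dot\rho,\dot c)$. Differentiating the last formula shows that the left side of \eqref{eq_dot} is $-\tilde V\cdot\mathcal J\dot NV$. Hence $\dot NE_+\subset E_+$, and $\dot N=0$ by Lemma \ref{lm_stroh}. The blocks of $\dot N$ give successively $\dot A=0$, $\dot R=0$ and $\dot K=0$. So $\dot\rho=0$ and $\dot c=0$ at a dense set of boundary points, which completes the induction.
\end{proof}

\section{The proof of Theorem \ref{thm_linear}}\label{sec_proof1}

\subsection{Extension and the choice of rays}\label{subsec_rays}

Extend $(\rho_1,c_1)$ smoothly to $\R^3$, keeping them positive and making them constant outside a compact set. By Proposition \ref{pp_bdry}, the same functions outside $\Omega$ give a smooth extension of $(\rho_2,c_2)$. Let $d_j$ be the distances of the extended media.

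Let $Z\subset\overline\Omega$ be the closure of the set where $(\rho_1,c_1)\neq(\rho_2,c_2)$. If the theorem fails, then
\[
r=\min_{x\in Z}d_1(x,\partial\Omega)<T/2.
\]
Let $x_*\in Z$ attain the minimum. The case $r=0$ is allowed. We will show that the coefficients agree near $x_*$, which is a contradiction.

There is a unit speed geodesic $\gamma$ of the first medium, with $\gamma(0)=y\in\partial\Omega$ and $\gamma(r)=x_*$, whose covector at $y$ is the inward conormal. Let $\theta_*$ be its covector at $x_*$. Fix a small $\delta>0$, with $r+\delta<T/2$, and with $\delta<r$ if $r>0$. Then $\gamma([-2\delta,r))$ does not meet $Z$. By continuity the coefficients agree at $x_*$, so the largest eigenvalue of the second medium is also simple near $\gamma([-2\delta,r])$.

Let $\gamma_j$ be the continuation of $\gamma$ up to the parameter $r+\delta$ as a geodesic of the $j$th medium. We take $\delta$ so small that $\gamma_j((0,r+\delta])\subset\Omega$, and that $2\delta$ is less than the injectivity radius of both metrics near $x_*$.

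\begin{lm}\label{lm_gamma}
For small $\delta$ the following hold.
\begin{enumerate}
\item[(a)] No point $\gamma(s)$ with $-\delta\leq s<r$ is conjugate to $x_*$ along $\gamma$.
\item[(b)] We have $s+d_j(y,\gamma_j(r+s))>r$ for $0<s\leq\delta$ and $j=1,2$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) The point $\gamma(-2\delta)$ has distance $2\delta$ from $\partial\Omega$, and every path from it to $x_*$ meets $\partial\Omega$. So $\gamma$ is minimizing on $[-2\delta,r]$.

(b) This is clear if $r=0$. If it fails with $r>0$, there is a path from $y$ to $x_*$ of length at most $r$ in the $j$th medium, which ends by running backwards along $\gamma_j$. Until the path first reaches $\{x\in\Omega:d_1(x,\partial\Omega)=r\}$, it stays where the two media agree, and this part already has length at least $r$. So this part is the whole path, and it is a shortest path from $\partial\Omega$ to $x_*$ in the first medium. It is therefore the conormal geodesic $\gamma$. But it arrives at $x_*$ with velocity $-\dot\gamma(r)$, which is a contradiction.
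\end{proof}

Let $\Phi_j^s$ be the Hamiltonian flow of $H_j$, and put $t_*=T/2$. Let $U$ be a small ball around $x_*$ with $U\cap\Omega$ connected. Let $\Theta$ be a small conic neighborhood of $\theta_*$, and put $\Theta_x=\Theta\cap\Sigma_x$. The sets $\Sigma_x$ and $\cX_x$ always refer to the first medium.

For $x\in U\cap\Omega$ and $\theta\in\Theta_x$, let $\ell_j(x,\theta)$ be the ray of the $j$th medium, over the time interval $[t_*-r-\delta,\,t_*+\delta]$, whose position and covector at time $t_*-\delta$ are $\Phi_1^{-\delta}(x,\theta)$. Thus $\ell_1(x,\theta)$ passes through $(t_*,x)$. Let $\ell_j^*(x,\theta)$ be the image of $\ell_j(x,\theta)$ under $t\mapsto2t_*-t$. It is also a ray, because $H_j$ is even.

By Lemma \ref{lm_gamma}(b), there is $\varepsilon>0$ such that $s+d_j(y,\gamma_j(r+s))>r+2\varepsilon$ for $\delta/2\leq s\leq\delta$. Put
\[
D_j^+=\{t>t_*-r-\varepsilon+d_j(y,\cdot)\},\qquad D_j^-=\{t<t_*+r+\varepsilon-d_j(y,\cdot)\}.
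\]
If $U$ and $\Theta$ are small enough, the rays $\ell_j$ are close to $(t,\gamma_j(r+t-t_*))$, and they have the following properties.
\begin{enumerate}
\item[(R1)] Each $\ell_j(x,\theta)$ crosses $\partial\Omega$ exactly once, transversally. The rays $\ell_1(x,\theta)$ and $\ell_2(x,\theta)$ coincide up to this crossing, and also up to time $t_*-\delta$.
\item[(R2)] The part of $\ell_j(x,\theta)$ over $\overline\Omega$ lies in $D_j^+$. The part with $t\geq t_*+\delta/2$ lies outside the closure of $D_j^-$.
\item[(R3)] For $\theta\neq\theta'$, the rays $\ell_1(x,\theta)$ and $\ell_1(x,\theta')$ meet only at $(t_*,x)$. The rays $\ell_2(x,\theta)$ and $\ell_2(x,\theta')$ meet at most once. If they do, they meet over $\Omega$ with different velocities.
\end{enumerate}
Here (R3) follows from Lemma \ref{lm_gamma}(a) for $t\leq t_*-\delta$, from the bound on the injectivity radius for later times, and from (R1).

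\subsection{Detection of the interaction on the boundary}

Fix $x\in U\cap\Omega$ with $c_1(x)$ generic. Call a point of $\cX_x$ \emph{accessible} if $-\theta_0,\theta_1,\theta_2,\theta_3\in\Theta_x$. This is an open condition. Any $\theta_0\in-\Theta_x$ and any distinct $\theta_1,\theta_2\in\Theta_x$ can be completed to an accessible quadruple, by taking $\theta_3$ close to $\theta_1$ on the plane section through the three points. To an accessible quadruple we associate the four rays
\begin{equation}\label{eq_rays}
\ell_j^*(x,-\theta_0),\qquad\ell_j(x,\theta_1),\qquad\ell_j(x,\theta_2),\qquad\ell_j(x,\theta_3).
\end{equation}
We let the $i$th ray carry the covector $\kappa_i\hat\theta_i(t)$.

Call the quadruple \emph{nonresonant} if, in both media, wherever two of the last three rays meet, the sum of their covectors is not characteristic. The meeting points are finite in number and do not depend on $\theta_0$. By Lemma \ref{lm_res}, for fixed $\theta_1,\theta_2,\theta_3$ all but finitely many accessible choices of $\theta_0$ are nonresonant.

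\begin{lm}\label{lm_detect}
Given an accessible nonresonant quadruple, there are boundary values $f_0,\dots,f_3$, depending on $\lambda$, for which the integrals $\cI_j$ of the two media, defined by \eqref{eq_I} with $J=\{1,2,3\}$, have the following properties.
\begin{enumerate}
\item[(a)] $\cI_1=C\lambda^2\rho_1(x)^{-1}\cA_1+O(\lambda)$, where $C\neq0$.
\item[(b)] $\cI_2=O(\lambda^{-\infty})$, unless the four rays \eqref{eq_rays} with $j=2$ have a common point.
\item[(c)] If $a_1=a_2$ near the rays, then $\cI_2=C\lambda^2\rho_2(x)^{-1}\cA_2+O(\lambda)$, with the same $C$.
\end{enumerate}
\end{lm}

\begin{proof}
In each medium take thin Gaussian beams $v_0,\dots,v_3$ along the rays \eqref{eq_rays}, with frequencies $\kappa_i$ and phases $\varphi_i$. Use the same initial values, outside $\overline\Omega$, for both media. By (R1), the two beams with index $i$ have the same Taylor coefficients at the point where they cross the boundary. So their boundary values differ by a negligible family. Let $f_i$ be the boundary value of $v_i$ in the first medium. We now work in either medium and drop the index $j$.

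For $i=1,2,3$, cut off $v_i$ in the time interval $(t_*+\delta/2,\,t_*+\delta)$. By (R2), $\cP v_i$ is the sum of a negligible family and a family that vanishes in $D^-$. By Section \ref{sec_well}, the same is true of $u_i-v_i$. Likewise, cut off $v_0$ in the reflected time interval. Then $u_0-v_0$ is negligible in $D^+$.

Next consider $u_{kl}$. If the rays $k$ and $l$ do not meet, put $v_{kl}=0$. If they meet, the matrix $P(d\varphi_k+d\varphi_l)$ is invertible near the meeting point. We can then solve
\[
\cP v_{kl}=\dv\big(\rho\,\cT(\nabla v_k,\nabla v_l)\big)
\]
up to a negligible error, by a series with phase $\varphi_k+\varphi_l$ whose amplitudes are found algebraically. The imaginary part of this phase has a nondegenerate zero at the meeting point. So we can take $v_{kl}$ supported near that point, which by (R3) is away from the boundary. In both cases $u_{kl}-v_{kl}$ is negligible in $D^-$, by the same argument as before.

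By Lemma \ref{lm_speed}, $F_{123}$ vanishes outside $D^+$. So we may replace $u_0$ by $v_0$ in \eqref{eq_I}. By the reflection of (R2), the restriction of $v_0$ to $\overline\Omega$ is supported in $D^-$. So we may then replace $u_i$ by $v_i$ and $u_{kl}$ by $v_{kl}$. This gives
\[
\cI=\int_0^T\!\!\int_\Omega\rho\Big(\cQ(\nabla v_0,\dots,\nabla v_3)+\sum_{(i,k,l)}\cT(\nabla v_0,\nabla v_i,\nabla v_{kl})\Big)dx\,dt+O(\lambda^{-\infty}).
\]
The integrand is negligible away from the common points of the four rays. This proves (b).

In the first medium the only common point is $(t_*,x)$. There the phase $\Psi=\sum\varphi_i$ satisfies $\Psi=0$ and $d\Psi=\sum\zeta_i=0$, and $\im\Psi''$ is positive definite. Put $\beta_i=\rho^{-1/2}\alpha_i$. At this point the leading amplitude of $\nabla v_i$ is $\sqrt{-1}\,\lambda\beta_iG_i$, and that of $\nabla v_{kl}$ is
\[
\lambda^2\beta_k\beta_l\,\big(P(\zeta_{kl})^{-1}\cT(G_k,G_l)\xi_{kl}\big)\otimes\xi_{kl}.
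\]
So the leading amplitude of the integrand is $\lambda^4\alpha_0\alpha_1\alpha_2\alpha_3\,\rho^{-1}\cA$. Stationary phase in four variables \cite[Theorem 7.7.5]{Ho} gives (a), with
\[
C=\alpha_0\alpha_1\alpha_2\alpha_3\,\det\big(\Psi''/(2\pi\sqrt{-1})\big)^{-1/2}.
\]
Under the assumption of (c), the rays, the Hessians of the phases and the $\alpha_i$ are the same in both media, by Lemma \ref{lm_beam}.
\end{proof}

\subsection{Determining the normalized stiffness tensor}

The map
\[
\cF=\Phi_2^\delta\circ\Phi_1^{-\delta}
\]
is defined on $U\times\Theta$. It is homogeneous and preserves the one form $\xi\cdot dx$. It satisfies $H_2\circ\cF=H_1$, because the media agree near $\gamma(r-\delta)$.

\begin{lm}\label{lm_point}
For $x\in U\cap\Omega$, the base point $\phi(x)$ of $\cF(x,\xi)$ does not depend on $\xi\in\Theta$.
\end{lm}

\begin{proof}
By continuity and (A2), we may assume that $c_1(x)$ is generic. By Proposition \ref{pp_A}, the nonresonant quadruples with $\cA_1\neq0$ are dense among the accessible ones. Since $\cI_1=\cI_2$, Lemma \ref{lm_detect} shows that their four rays in the second medium have a common point. This property is preserved under limits. Hence the rays
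\[
\ell_2^*(x,\theta),\qquad\ell_2(x,\theta_1),\qquad\ell_2(x,\theta_2)
\]
have a common point for all $\theta,\theta_1,\theta_2\in\Theta_x$ with $\theta_1\neq\theta_2$.

Fix $\theta_1$ and $\theta_2$. By (R3), all the rays $\ell_2^*(x,\theta)$ pass through one point $q$, and they have no other common point. Varying $\theta_1$ and $\theta_2$, we see that all the rays $\ell_2(x,\theta)$ pass through $q$ too. The reflection $t\mapsto2t_*-t$ exchanges the two families, so it fixes $q$. Thus all the rays $\ell_2(x,\theta)$ have the same position at time $t_*$.
\end{proof}

The function $\phi$ is the restriction of a smooth function on $U$, namely the base point of $\cF(\cdot,\theta_*)$. Write $\cF(x,\xi)=(\phi(x),\tilde\xi)$. Since $\cF$ preserves $\xi\cdot dx$, we have $\xi=D\phi^T\tilde\xi$. So $D\phi$ is invertible, and
\[
H_2\big(\phi(x),D\phi(x)^{-T}\xi\big)=H_1(x,\xi),\qquad x\in U\cap\Omega,\quad\xi\in\Theta.
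\]
By Proposition \ref{pp_rigid}, $D\phi(x)$ is conformal whenever $c_1(x)$ is generic. By (A2) it is conformal on all of $U\cap\Omega$. Liouville's theorem states that a smooth conformal map of a connected open subset of $\R^3$ is the restriction of a M\"obius transformation. So this is true of $\phi$.

For small $s>0$, the map $\cF$ is the identity near $\Phi_1^{-s}(x_*,\theta_*)$, because the trajectories involved avoid $Z$. Hence $\cF$ agrees with the identity to infinite order at $(x_*,\theta_*)$, and so does $\phi$ at $x_*$. The M\"obius transformation is therefore the identity. The second part of Proposition \ref{pp_rigid} and (A2) now give
\[
a_1=a_2\qquad\text{in }U.
\]

\subsection{Determining the density}\label{subsec_density}

Repeat the construction of Section \ref{subsec_rays} with smaller $\delta$, $U$ and $\Theta$. Then all the rays lie over an open set where $a_1=a_2$. Let $x\in U\cap\Omega$ have $c_1(x)$ generic. By Lemma \ref{lm_detect}(a) and (c), and by continuity,
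\[
\rho_1(x)^{-1}\cA_1=\rho_2(x)^{-1}\cA_2
\]
on a nonempty open subset of $\cX_x$. Proposition \ref{pp_A} with $\mu_j=\rho_j(x)^{-1/2}$ gives
\begin{equation}\label{eq_conclusion}
\rho_1(x)=\rho_2(x),\qquad c_1^{(3)}(x)=c_2^{(3)}(x),\qquad c_1^{(4)}(x)=c_2^{(4)}(x).
\end{equation}
Such points $x$ are dense in $U\cap\Omega$. Hence $(\rho_1,c_1)=(\rho_2,c_2)$ in $U$, which contradicts $x_*\in Z$. Theorem \ref{thm_linear} is proved. \qed

\section{The proof of Theorem \ref{thm_nonlinear}}\label{sec_proof2}

The linear coefficients now agree in $\Omega_T$. So the construction of Section \ref{subsec_rays} can be made at any $x_*\in\Omega_T$, with $r=d_1(x_*,\partial\Omega)$. The argument of Section \ref{subsec_density} gives \eqref{eq_conclusion} near $x_*$. This proves the cases $m=3$ and $m=4$.

Let $m\geq5$, and assume that the constants of order less than $m$ agree in $\Omega_T$. Put $b=c_1^{(m)}-c_2^{(m)}$ and $\psi=\min(d_1(\cdot,\partial\Omega),T/2)$. Lemma \ref{lm_speed} applies to $\psi$ and to $T-\psi$ in both media. Hence all $u_J$ vanish for $t<\psi$, and $u_0$ vanishes for $t>T-\psi$. The remaining region $\{\psi<t<T-\psi\}$ lies over $\Omega_T$.

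For $|J|\leq m-2$, the equation \eqref{eq_uJ} involves only constants of order less than $m$. By induction on $|J|$ and Lemma \ref{lm_speed}, these $u_J$ are the same in both media for $t<T-\psi$. Similarly, $u_0$ is the same in both media for $t>\psi$. Subtracting the identities \eqref{eq_I} for $J=\{1,\dots,m-1\}$, we obtain
\begin{equation}\label{eq_b}
\int_0^T\!\!\int_\Omega b\big(e(u_0),\dots,e(u_{m-1})\big)\,dx\,dt=0,
\end{equation}
where the $u_i$ are solutions in the first medium.

Let $x=x_*\in\Omega_T$ have $c_1(x)$ generic. Choose $\theta_0\in-\Theta_x$ and $\theta_1,\dots,\theta_{m-1}\in\Theta_x$, no four of them coplanar. Such choices are dense. Since $m\geq5$, each $\hat\theta_i$ is a linear combination of the others. So there is a relation $\sum\kappa_i\hat\theta_i=0$ in which every $\kappa_i$ is nonzero.

Use Gaussian beams with these frequencies in \eqref{eq_b}, as in the proof of Lemma \ref{lm_detect}. Their rays have only the point $(t_*,x)$ in common, and stationary phase gives
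\[
b(x)\big(e(\theta_0),\dots,e(\theta_{m-1})\big)=0.
\]
By continuity this holds for all $\theta_0\in-\Theta_x$ and $\theta_1,\dots,\theta_{m-1}\in\Theta_x$. By Lemma \ref{lm_quadric}, the matrices in each argument span $\Sym$, so $b(x)=0$. By (A2), $b=0$ in $\Omega_T$. \qed

\end{document}
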